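\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\sphere}{\widehat{\mathbb C}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\PC}{\operatorname{PC}(f)}
\newcommand{\Pcl}{\mathcal P(f)}
\newcommand{\Bas}{\mathcal B(f)}
\newcommand{\Tree}{\mathcal T}
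\newcommand{\J}{J(f)}
\newcommand{\dhyp}{\dim_{\mathrm{hyp}}}

\title{Dimensions of polynomial Julia sets\\ without hyperbolicity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a complex polynomial of degree at least two without neutral cycles.
We prove that the box dimension of the Julia set $\J$ exists and equals its
Hausdorff dimension, and that this number is the hyperbolic dimension of $f$
unless $\J$ has positive area. No condition is placed on the critical orbits,
and $f$ may be infinitely renormalizable. The same conclusions hold for every
quadratic polynomial without a Siegel disk. We also prove that the Poincar\'e
exponent of each attracting basin equals the hyperbolic dimension, for all
quadratic polynomials and for all polynomials without irrationally neutral
fixed points. The key estimate replaces each preimage of a point in a basin by
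an inverse branch defined on a fixed domain that meets $\J$, with only a
logarithmic loss in the derivative.
\end{abstract}

{\small\noindent\textit{2020 Mathematics Subject Classification:} 37F35, 37F10, 28A80.\\
\textit{Keywords:} Julia sets, Hausdorff dimension, box dimension, hyperbolic
dimension, Poincar\'e exponent.}

\section{Introduction}\label{sec:intro}

Let $f$ be a rational map of degree at least two. The size of its Julia set
$\J$ can be measured by the Hausdorff dimension $\dim_H$, by the lower and upper
box dimensions $\underline{\dim}_B$ and $\overline{\dim}_B$, or dynamically. The
{\it hyperbolic dimension} $\dhyp(f)$ is the supremum of the Hausdorff
dimensions of the compact forward invariant subsets of $\J$ on which $f$ is
uniformly expanding. One always has
\begin{equation}\label{eq:chain}
 \dhyp(f)\le\dim_H\J\le\underline{\dim}_B\J\le\overline{\dim}_B\J\le2 .
\end{equation}
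The first number in this chain is well understood. It is the first zero of the
geometric pressure~\cite{PRLS} and the least exponent of a conformal
measure~\cite{DU91,P93}. Two questions are therefore basic.
\begin{itemize}
\item[(Q1)] Does the box dimension of $\J$ exist and equal $\dim_H\J$?
\item[(Q2)] If $\J$ has zero area, is $\dim_H\J=\dhyp(f)$?
\end{itemize}
For analytically finite Kleinian groups, the analogous questions were answered
by Bishop and Jones~\cite{BJ} and Bishop~\cite{Bishop}. For rational maps, the
relations between these dimensions are discussed in the surveys of
Urba\'nski~\cite{Urbanski}, Lyubich~\cite[Section~2.13]{Lyubich} and
Przytycki~\cite{P18}.

The first four numbers in~\eqref{eq:chain} coincide for hyperbolic
maps~\cite{Sullivan}. They also coincide for parabolic and geometrically finite
maps, by Denker and Urba\'nski~\cite{DU92} and McMullen~\cite{McMullen}.
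Przytycki~\cite{P98} treated a class of Collet--Eckmann maps, and Graczyk and
Smirnov~\cite{GS} treated maps satisfying summability conditions. Li and
Shen~\cite{LS} proved the equality for backward contracting maps; see also
Rivera-Letelier and Shen~\cite{RLS}. Each of these results assumes that the
critical orbits in $\J$ are finite or satisfy some expansion condition.

Avila and Lyubich~\cite{AL08} answered both questions affirmatively for
Feigenbaum maps, which satisfy no such condition. Their argument uses a disk
that meets the Julia set and misses the postcritical set. They later
constructed Feigenbaum quadratic polynomials with $\dhyp(f)<2$ whose Julia sets
have positive area~\cite{AL22}. Thus the assumption on the area in (Q2) cannot
be dropped. To our knowledge, both questions have remained open even for
quadratic polynomials without neutral cycles.

The natural approach is through the {\it Poincar\'e series}
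\[
 \Xi_t(y)=\sum_{n\ge0}\ \sum_{w\in f^{-n}(y)}|Df^n(w)|^{-t}
\]
at a point $y$ of the Fatou set. When $\J$ has zero area, its exponent of
convergence controls the upper box dimension~\cite{Bishop}. For $t>\dhyp(f)$ the
pressure is nonpositive, so the inner sums grow at most
subexponentially~\cite{P99,PRLS}. This does not give convergence, because the
pressure may vanish for all such $t$. The difficulty lies in the preimages whose
time $n$ is much larger than $\log|Df^n(w)|$.

In this article we answer (Q1) and (Q2) for all polynomials without neutral
cycles. The method comes from the work of Ji on shrinking
targets~\cite[Section~2]{Ji}, which builds on~\cite{LS}. There, a ball of radius
$r$ is shown to contain the image of a fixed disk under an inverse branch with
derivative at least $cr^{1+\epsilon}$. Backward contraction bounds the loss
caused by critical points, and univalence comes from a choice between two
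disjoint disks. We keep the form of this estimate and the choice among disjoint
disks. We use a number of disks that grows with $\log(1/r)$, and this removes
the need for backward contraction.

\subsection{Statement of results}

From now on $f$ is a polynomial of degree $d\ge2$, and we write
$\delta=\dhyp(f)$. Unless stated otherwise, distances and derivatives are
Euclidean. Let $\Crit(f)$ be the set of critical points of $f$ in $\C$, and put
\[
 \PC=\bigcup_{n\ge1}f^n(\Crit(f)),\qquad \Pcl=\overline{\PC}.
\]
Let $\Omega_\infty\subset\C$ be the basin of infinity. Let $\Bas$ be the union
of $\Omega_\infty$ and the basins of all attracting cycles, superattracting ones
included. A cycle is {\it neutral} if its multiplier has modulus one. It is
{\it irrationally neutral} if, in addition, the multiplier is not a root of
unity.

\begin{definition}\label{def:class}
Let $\mathscr P$ be the class of polynomials $f$ of degree at least two such
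that $f$ has no irrationally neutral fixed point, or $\J\not\subset\Pcl$.
\end{definition}

Every quadratic polynomial belongs to $\mathscr P$. Indeed, Dudko and
Lyubich~\cite{DL} proved that if a quadratic polynomial has an irrationally
neutral fixed point, then its critical orbit lies in a compact invariant set on
which the polynomial is injective. Such a set cannot contain $\J$. This is our
only use of~\cite{DL}.

\begin{theorem}\label{thm:main}
Let $f$ be a polynomial of degree at least two without neutral cycles. More
generally, let $f\in\mathscr P$ have no parabolic cycles and no Siegel disks.
Then the box dimension of $\J$ exists, and
\[
 \dim_B\J=\dim_H\J=
 \begin{cases}
  \dhyp(f),&\text{if }\area\J=0,\\
  2,&\text{if }\area\J>0.
 \end{cases}
\]
In the first case there are $C,\beta>0$ such that, for $0<r<1/2$, the set $\J$
can be covered by at most $Cr^{-\delta}\log^\beta(1/r)$ balls of radius $r$.
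\end{theorem}

\begin{corollary}\label{cor:quadratic}
For every quadratic polynomial $f$ without a Siegel disk,
$\dim_B\J=\dim_H\J$. This number equals $\dhyp(f)$ if $\area\J=0$.
\end{corollary}

Theorem~\ref{thm:main} is deduced from a counting estimate, which allows neutral
cycles of every type. For $y\in\C$ and $r>0$, put
\[
 \Tree_y(r)=\bigl\{(n,w): n\ge0,\ f^n(w)=y,\ |Df^n(w)|\le1/r\bigr\}.
\]

\begin{theorem}\label{thm:count}
Let $f\in\mathscr P$. There is $\beta>0$ with the following properties.
\begin{enumerate}
\item[(1)] For every $y\in\Bas\setminus\Pcl$ there is $C_y>0$ such that
\begin{equation}\label{eq:count}
 \#\Tree_y(r)\le C_y\,r^{-\delta}\log^\beta(1/r)\qquad(0<r<1/2).
\end{equation}
\item[(2)] For every such $y$, the series $\Xi_t(y)$ converges for $t>\delta$
and diverges for $t<\delta$.
\item[(3)] There is $C>0$ such that, for $0<r<1/2$,
\[
 \area\{z\in\Bas:\dist(z,\J)<r\}\le Cr^{2-\delta}\log^\beta(1/r).
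\]
\end{enumerate}
\end{theorem}

When $y\in\Omega_\infty$ and $\J\not\subset\Pcl$, the equality of exponents
in~(2) is essentially the one in~\cite{AL08}. The new content concerns basins
whose boundary lies in $\Pcl$. We do not answer (Q1) and (Q2) for general
rational maps, for polynomials with Siegel disks, for general polynomials with
parabolic cycles, or for polynomials outside $\mathscr P$.

\subsection{Outline of the proof}

Fix a domain $V$ that meets $\J$. By means of a conformal measure, one sees that
at most $Cr^{-\delta}$ inverse branches on $V$ have derivative at least $r$ at a
given point. So it suffices to attach such a branch to each
$(n,w)\in\Tree_y(r)$, injectively and with a small loss in the derivative.

We choose $V$ to be a puzzle piece that carries two contracting inverse
branches. Their compositions of length $k$ give about $2^k$ disjoint cylinders
$V_\omega\subset V$. The base point $y$ can be moved to each cylinder along a
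path in the basin. This moves $w$ to a point $w_\omega$ and changes the
derivative by a factor of at most $L^k$. In particular,
\[
 \dist(w_\omega,\J)\ge cL^{-k}r .
\]

Suppose that for no $\omega$ is the pullback of $V_\omega$ containing $w_\omega$
univalent. Then a single critical point accounts for a fixed proportion of the
failures. The corresponding pullbacks around that critical point are nested, so
one of the points $w_\omega$ has an orbit that visits a fixed proportion of all
the cylinders. The first entries of this orbit into the cylinders produce a long
nest of pullbacks of bounded degree, and we obtain
\[
 \dist(w_\omega,\J)\le C\exp(-c\,2^k/k).
\]
The two bounds are incompatible when $2^k$ is of order $\log^2(1/r)$. For this
$k$ one of the pullbacks is univalent, and the loss $L^k$ is a power of
$\log(1/r)$. The time $n$ plays no role in these estimates.

Section~\ref{sec:branches} carries out this argument.
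Section~\ref{sec:horseshoes} constructs the domain $V$ for each attracting
basin. Section~\ref{sec:proofs} contains the proofs of the theorems.

\section{Nice domains and inverse branches}\label{sec:branches}

A {\it pullback} of a domain $U$ with {\it time} $n\ge0$ is a component $W$ of
$f^{-n}(U)$. Its {\it degree} is the degree of $f^n:W\to U$. Pullbacks of a
bounded simply connected domain are simply connected, by the maximum principle,
and they all lie in one bounded set. An {\it inverse branch} on $U$ is a
holomorphic map $\phi:U\to\C$ with $f^n\circ\phi=\mathrm{id}$ for some $n\ge0$.
Its image is a pullback of degree one, and $\phi$ determines $n$. Orbits include
their starting point.

\begin{definition}
A bounded simply connected domain $V$ is {\it nice} if
$f^n(\partial V)\cap V=\varnothing$ for every $n\ge0$.
\end{definition}

\begin{definition}\label{def:horseshoe}
Let $\Omega$ be a component of $\Bas$ with $f(\Omega)=\Omega$. A {\it nice
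horseshoe for $\Omega$} consists of a nice domain $V$ that meets both $\J$ and
$\Omega$, and two inverse branches $F_0,F_1$ on $V$ of the same iterate $f^q$,
such that:
\begin{itemize}
\item[(H1)] $F_0(V)$ and $F_1(V)$ are disjoint and relatively compact in $V$;
\item[(H2)] $F_i(V\cap\Omega)\subset\Omega$ for $i=0,1$;
\item[(H3)] every critical orbit that meets $V$ also meets $F_0(V)$.
\end{itemize}
\end{definition}

This section is devoted to the following estimate.

\begin{proposition}[Inverse branches with large derivative]\label{prop:branches}
Let $(V,F_0,F_1)$ be a nice horseshoe for $\Omega$, and let
$y\in(V\cap\Omega)\setminus\Pcl$. There are $\beta_0,r_0>0$ such that for every
$0<r<r_0$ there is an injective map $(n,w)\mapsto\phi_{n,w}$ from $\Tree_y(r)$
to the set of inverse branches on $V$, with
\[
 |D\phi_{n,w}(y)|\ge r\log^{-\beta_0}(1/r).
\]
\end{proposition}

\subsection{Preparations}

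The first two lemmas are standard; see for instance~\cite{RL} for nice sets in
the complex setting. We include the short proofs. Put $D=2^{d-1}$. If the orbit
of $z$ first meets a domain $U$ at time $n$, the pullback of $U$ with time $n$
that contains $z$ is called a {\it first entry domain} of $U$.

\begin{lemma}\label{lem:nice}
Let $U$ be a bounded simply connected domain, and let $W$ be a pullback of $U$
with time $n$.
\begin{enumerate}
\item[(1)] If $W,f(W),\dots,f^{n-1}(W)$ are pairwise disjoint, then $W$ has
degree at most $D$.
\item[(2)] If $U$ is nice, then $W$ is nice, and $W$ contains every pullback of
$U$ with time at least $n$ that meets it.
\item[(3)] If $U$ is nice and $W$ is a first entry domain, then $f^j(W)$ is
disjoint from $U$ for $0\le j<n$, and $W$ has degree at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $f^j(W)$ contains $e_j$ critical points, counted with multiplicity, then
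$f$ has degree $1+e_j\le2^{e_j}$ on it. Disjointness gives
$\sum_{j<n}e_j\le d-1$.

(2) We have $f^n(\partial W)\subset\partial U$. Hence the orbit of a point of
$\partial W$ stays outside $U$ from time $n$ on. Such a point therefore lies in
no pullback of $U$ with time at least $n$, and it is never mapped into $W$. Both
assertions follow.

(3) If $f^j(W)$ met $U$ for some $j<n$, it would lie in $U$ by~(2), contrary to
the definition of a first entry. If $f^i(W)$ met $f^j(W)$ with $i<j<n$, then
$f^{n-j+i}(W)$ would meet $U$. So~(1) applies.
\end{proof}

For a bounded simply connected domain $W$, let $\diam_W$ denote diameter in the
hyperbolic metric of $W$.

\begin{lemma}\label{lem:blaschke}
For all $H>0$ and $N\ge1$ there is $H'>0$ with the following property. Let
$g:W\to W'$ be a proper holomorphic map of degree at most $N$ between bounded
simply connected domains. If $X\subset W$ is connected and
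$\diam_{W'}g(X)\le H$, then $\diam_WX\le H'$.
\end{lemma}

\begin{proof}
We may assume that $W$ and $W'$ are the unit disk and that $0\in g(X)$. Then
$|g|\le t$ on $X$, where $t<1$ depends only on $H$. The map $g$ is a product of
at most $N$ automorphisms of the disk. At each point of $X$, one of them has
modulus at most $t^{1/N}$. So the connected set $X$ is covered by at most $N$
hyperbolic disks whose radius depends only on $H$ and $N$.
\end{proof}

Let $\gamma$ be a path in $\C\setminus\Pcl$ from $y$ to $y'$. For each $n$,
lifting $\gamma$ by $f^n$ defines a bijection
$T_\gamma:f^{-n}(y)\to f^{-n}(y')$. Cover $\gamma$ by finitely many disks whose
doubles miss $\Pcl$. The Koebe distortion theorem then gives $C_\gamma\ge1$ such
that
\begin{equation}\label{eq:path}
 C_\gamma^{-1}\le\frac{|Df^n(T_\gamma w)|}{|Df^n(w)|}\le C_\gamma
 \qquad\text{for all }n\ge0,\ w\in f^{-n}(y).
\end{equation}

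The set $\Pcl\cap\Bas$ consists of attracting periodic points and finitely many
orbits that converge to attracting cycles or to infinity. In particular,
$\Omega\setminus\Pcl$ is connected for every component $\Omega$ of $\Bas$. The
paths in the next lemma are the branches of a geometric coding tree in the sense
of Przytycki~\cite{P85}.

\begin{lemma}\label{lem:tree}
Let $\Omega$ be an invariant component of $\Bas$, let
$y\in\Omega\setminus\Pcl$, and let $q\ge1$. There is $L\ge2$ such that for every
$k\ge0$ and $y'\in\Omega\cap f^{-qk}(y)$, some path $\gamma$ in
$\Omega\setminus\Pcl$ from $y$ to $y'$ satisfies
\[
 |Df^{n+qk}(T_\gamma w)|\le L^k|Df^n(w)|
 \qquad\text{for all }n\ge0,\ w\in f^{-n}(y).
\]
\end{lemma}

\begin{proof}
Preimages of $y$ lie outside $\Pcl$, since $\Pcl$ is forward invariant. For each
of the finitely many $u\in\Omega\cap f^{-q}(y)$, fix a path $\gamma_u$ in
$\Omega\setminus\Pcl$ from $y$ to $u$. Take $L\ge2$ with
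$L\ge C_{\gamma_u}|Df^q(u)|$ for all $u$. By~\eqref{eq:path}, this proves the
case $k=1$. The case $k=0$ is trivial.

Suppose the assertion holds for $k$. Let $y'\in\Omega\cap f^{-q(k+1)}(y)$ and
$u=f^{qk}(y')$. Lift $\gamma_u$ by $f^{qk}$ to a path that ends at $y'$. This
lift lies in $\Bas\setminus\Pcl$, hence in $\Omega$, and it starts at a point
$y''\in\Omega\cap f^{-qk}(y)$. Append it to the path from $y$ to $y''$ given by
the induction hypothesis. Its lifts by $f^n$ are lifts of $\gamma_u$ by
$f^{n+qk}$. So the case $k=1$, with $n+qk$ in place of $n$, contributes one more
factor $L$.
\end{proof}

\subsection{Orbits that visit many cylinders}

Fix a nice horseshoe $(V,F_0,F_1)$ and put $U=F_0(V)$. This is a pullback of $V$
with time $q$, so it is nice.

\begin{lemma}\label{lem:space}
There is $H>0$ such that every pullback $Z$ of $U$ that meets $V$ satisfies
$Z\subset V$ and $\diam_VZ\le H$.
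\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nice}(2), each pullback of $U$ lies in a first entry domain of
$U$. So we may assume that $Z$ is a first entry domain, with time $n$. Let
$\widehat Z\supset Z$ be the pullback of $V$ with time $n$. It meets $V$, so
$\widehat Z\subset V$.

We claim that
\begin{equation}\label{eq:avoid}
 f^j(\widehat Z)\cap U=\varnothing\qquad(0\le j\le n-q).
\end{equation}
Indeed, $f^j(\widehat Z)$ is a pullback of $V$ with time at least $q$. If it met
$U$, it would lie in $U$, and so would $f^j(Z)$. This contradicts
Lemma~\ref{lem:nice}(3).

By (H3), there is $e\ge0$ such that each critical orbit that meets $V$ meets $U$
at a time at most $e$. Suppose that $f^j(\widehat Z)$ contains a critical point
$c$, with $j<n$. Then $f^{n-j}(c)\in V$, so $f^i(c)\in U$ for some $i\le e$. Now
\eqref{eq:avoid} forces $j+i>n-q$, and hence $n-j<q+e$. Thus $\widehat Z$ has
degree at most $d^{\,q+e}$. Since $\diam_VU<\infty$, Lemma~\ref{lem:blaschke}
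bounds $\diam_{\widehat Z}Z$ by a constant. Finally,
$\diam_VZ\le\diam_{\widehat Z}Z$ by the Schwarz lemma.
\end{proof}

For $k\ge1$, let $\Sigma_k$ be the set of words $\omega\in\{0,1\}^k$ with
$\omega_1=0$. Put
\[
 F_\omega=F_{\omega_1}\circ\dots\circ F_{\omega_k},\qquad V_\omega=F_\omega(V).
\]
We call the sets $V_\omega$, $\omega\in\Sigma_k$, the {\it cylinders of level
$k$}. They are $2^{k-1}$ pairwise disjoint nice subdomains of $U$, and $f^{qk}$
maps each of them conformally onto $V$.

\begin{lemma}\label{lem:visits}
There are $C,\kappa>0$ such that, for all $k,l\ge1$, if the orbit of a point $z$
meets $l$ distinct cylinders of level $k$, then
\[
 \dist(z,\J)\le Ce^{-\kappa l/k}.
\]
\end{lemma}

\begin{proof}
The first entry times of $z$ into the $l$ cylinders are distinct. We can select
$s\ge l/(qk)$ of them, $t_1<\dots<t_s$, with $t_{j+1}\ge t_j+qk$. Let $W_j\ni z$
be the first entry domain that corresponds to $t_j$. By
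Lemma~\ref{lem:nice}(3), it is a pullback of $V$ with time $t_j+qk$ and degree
at most $D$. Hence $W_1\supset\dots\supset W_s$.

For $j<s$, the connected set $f^{t_j+qk}(W_{j+1})$ lies in $V$. It is mapped by
$f^{t_{j+1}-t_j-qk}$ onto a cylinder, so it lies in a pullback of $U$. By
Lemma~\ref{lem:space}, its hyperbolic diameter in $V$ is at most $H$.
Lemma~\ref{lem:blaschke} gives
\begin{equation}\label{eq:nest}
 \diam_{W_j}W_{j+1}\le H',
\end{equation}
where $H'$ depends only on $H$ and $D$.

Let $\rad(W,z)$ be the conformal radius of $W$ at $z$. By~\eqref{eq:nest} and
the Schwarz lemma, $\rad(W_{j+1},z)\le\theta\rad(W_j,z)$, where $\theta<1$
depends only on $H'$. The radius $\rad(W_1,z)$ is bounded by a constant. If
$s\ge2$, then~\eqref{eq:nest} and the Koebe distortion theorem give
\[
 \diam W_s\le C_1\rad(W_{s-1},z)\le C_2\theta^{s}.
\]
After increasing $C_2$, the bound $\diam W_s\le C_2\theta^s$ also holds for
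$s=1$. The domain $W_s$ meets $\J$ because $V$ does. The lemma follows with
$\kappa=-q^{-1}\log\theta$.
\end{proof}

\begin{lemma}\label{lem:pigeon}
Let $k\ge1$. For each $\omega\in\Sigma_k$, let $W_\omega$ be a pullback of
$V_\omega$ of degree greater than one. Then there is $\omega^*\in\Sigma_k$ such
that the orbit of every point of $W_{\omega^*}$ meets at least $2^{k-1}/(d-1)$
cylinders of level $k$.
\end{lemma}

\begin{proof}
Let $n_\omega$ be the time of $W_\omega$. For some $j<n_\omega$, the domain
$Y_\omega=f^j(W_\omega)$ contains a critical point $c_\omega$. There are a
critical point $c$ and a set $A\subset\Sigma_k$, with $\#A\ge2^{k-1}/(d-1)$,
such that $c_\omega=c$ for all $\omega\in A$. The domains $Y_\omega$,
$\omega\in A$, are pullbacks of $V$ that contain $c$. By
Lemma~\ref{lem:nice}(2), they are totally ordered by inclusion. Let
$Y_{\omega^*}$ be the smallest. The orbit of a point of $W_{\omega^*}$ passes
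through $Y_{\omega^*}$. It thus meets $Y_\omega$, and later $V_\omega$, for
every $\omega\in A$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:branches}}

Take $L$ from Lemma~\ref{lem:tree}, and fix $a>0$ with
$B(y,a)\subset\Omega\setminus\Pcl$. For small $r>0$, let $k$ be the integer with
\begin{equation}\label{eq:k}
 \log^2(1/r)\le2^k<2\log^2(1/r).
\end{equation}
By (H1) and (H2), the point $y_\omega=F_\omega(y)$ belongs to
$\Omega\cap f^{-qk}(y)$ for every $\omega\in\Sigma_k$. Fix a path from $y$ to
$y_\omega$ as in Lemma~\ref{lem:tree}, and write $T_\omega$ for the associated
bijections.

Let $(n,w)\in\Tree_y(r)$ and put $w_\omega=T_\omega w$. Then
\begin{equation}\label{eq:derivative}
 f^n(w_\omega)=y_\omega,\qquad |Df^{n+qk}(w_\omega)|\le L^k/r .
\end{equation}
The inverse branch of $f^{n+qk}$ on $B(y,a)$ that sends $y$ to $w_\omega$ omits
$\J$. The Koebe one-quarter theorem gives
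\begin{equation}\label{eq:lower}
 \dist(w_\omega,\J)\ge\tfrac14aL^{-k}r\qquad\text{for every }\omega\in\Sigma_k.
\end{equation}

Let $W_\omega\ni w_\omega$ be the pullback of $V_\omega$ with time $n$. Suppose
that every $W_\omega$ has degree greater than one. Lemmas~\ref{lem:pigeon}
and~\ref{lem:visits}, together with~\eqref{eq:lower}, then give
\[
 \tfrac14aL^{-k}r\le C\exp\Bigl(-\frac{\kappa\,2^{k-1}}{(d-1)k}\Bigr).
\]
By~\eqref{eq:k}, $k\log L+\log(1/r)=o(2^k/k)$ as $r\to0$. So this inequality
fails for all $r$ below a constant $r_0$, which is independent of $(n,w)$.

Thus, for $r<r_0$, we can choose $\omega=\omega(n,w)$ such that $W_\omega$ has
degree one. Then $f^{n+qk}:W_\omega\to V$ is conformal. Let $\phi_{n,w}$ be its
inverse. We have $\phi_{n,w}(y)=w_\omega$, so~\eqref{eq:derivative}
and~\eqref{eq:k} give
\[
 |D\phi_{n,w}(y)|\ge L^{-k}r\ge r\log^{-\beta_0}(1/r),
 \qquad\beta_0=1+2\log_2L,
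\]
after decreasing $r_0$.

It remains to check injectivity. The integer $k$ depends only on $r$. The branch
$\phi=\phi_{n,w}$ determines $n+qk$, and hence $n$. It determines $\omega$,
because $f^n(\phi(y))\in V_\omega$. Finally, $w=T_\omega^{-1}(\phi(y))$.
\qed

\section{Construction of nice horseshoes}\label{sec:horseshoes}

We now show that the hypothesis of Proposition~\ref{prop:branches} can be met.

\begin{proposition}\label{prop:existence}
Every polynomial $f$ of degree at least two has an iterate that leaves each
periodic component of $\Bas$ invariant and has a nice horseshoe for each bounded
one. If $f$ has no irrationally neutral fixed point, this iterate can be chosen
to have a nice horseshoe for $\Omega_\infty$ as well.
\end{proposition}

The puzzles we use are those of Branner and Hubbard~\cite{BH}, Yoccoz, and
Roesch and Yin~\cite{RY}. We need only one periodic point at which the pieces
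shrink, and this requires no control of the critical orbits. We rely on the
following results.

\begin{fact}\label{fact:known}
Let $f$ be a polynomial of degree at least two.
\begin{enumerate}
\item[(1)] Every bounded attracting or parabolic Fatou component is a Jordan
domain~\cite{RY}.
\item[(2)] If $\J$ is connected, then every rational external ray lands. Every
repelling periodic point is the landing point of a nonempty finite set of rays,
all of them periodic~\cite[\S18]{Milnor}.
\item[(3)] In general, a repelling periodic point $p$ such that $\{p\}$ is not a
component of $\J$ is the landing point of a periodic, possibly non-smooth,
external ray~\cite{LP}.
\end{enumerate}
\end{fact}

\subsection{Puzzles and periodic nests}

Fix $R$ such that $|f(z)|\ge2|z|$ for $|z|\ge R$, and put
$T_\infty=\{|z|\ge R\}\cup\{\infty\}$. A {\it puzzle} is a closed connected set
$\Gamma\subset\sphere$ such that $T_\infty\subset\Gamma$,
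$f(\Gamma)\subset\Gamma$, and $\Gamma\cap\J$ is finite. The {\it pieces of depth
$n$} are the components of $\C\setminus f^{-n}(\Gamma)$. Pieces of depth zero
are bounded and simply connected, and they are nice because $\Gamma$ is forward
invariant. The other pieces are their pullbacks, so all pieces are nice.

In this section, $X$ denotes either $\J$ or the boundary of a bounded invariant
attracting or parabolic component $\Omega$. In the second case, the Riemann map
of $\Omega$ extends to the closed disk, by Fact~\ref{fact:known}(1). It
conjugates $f|_{\overline\Omega}$ to a Blaschke product whose Julia set is the
unit circle. So in both cases $X$ is perfect, periodic points are dense in $X$,
and every nonempty relatively open subset of $X$ is mapped onto $X$ by all large
iterates.

Put $X_*=X\setminus\bigcup_{n\ge0}f^{-n}(\Gamma)$. The set $X\setminus X_*$ is
countable and contains only finitely many periodic points. For $x\in X_*$, let
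$Y_n(x)$ be the piece of depth $n$ that contains $x$. The sequence
$(Y_n(x))_{n\ge0}$ is the {\it nest} of $x$, and
\[
 I(x)=\bigcap_{n\ge0}\overline{Y_n(x)}
\]
is the {\it impression} of the nest. Since $f(Y_{n+1}(x))=Y_n(f(x))$, the map
$f$ acts on nests, and $f(I(x))\subset I(f(x))$. Impressions are disjoint from
$\Omega_\infty$.

\begin{definition}
A puzzle $\Gamma$ is {\it adapted to $X$} if
\begin{itemize}
\item[(A1)] for some $n$, at least two pieces of depth $n$ meet $X$;
\item[(A2)] only finitely many nests of points of $X_*$ have an impression that
meets $\Gamma$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:periodic}
If $\Gamma$ is adapted to $X$, there is a repelling periodic point
$x\in X_*\setminus\PC$ with $\diam Y_n(x)\to0$.
\end{lemma}

\begin{proof}
{\it Step 1. There are infinitely many nests of periodic points.} The number of
pieces of depth $n$ that meet $X$ is nondecreasing in $n$. Suppose that it is
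constant for $n\ge n_1$, and let $Y$ be such a piece of depth $n_1$. Then all
points of $Y\cap X_*$ have the same nest. Hence so do all points of
$f^j(Y\cap X_*)$, for each $j$. For large $j$ this set is $X_*$, which
contradicts (A1). So the number of these pieces tends to infinity. Each of them
contains a periodic point of $X_*$.

{\it Step 2. Choice of $x$.} Call a nest {\it exceptional} if its impression
meets $\Gamma$, or if all its pieces contain a given critical point, or if all
its pieces contain a given periodic point of $\PC$. There are finitely many
exceptional nests. Nests of periodic points are periodic under the action of
$f$, so only finitely many of them have an exceptional nest in their orbit. By
Step~1, there is a periodic point $x\in X_*$ such that no point of its orbit has
an exceptional nest. In particular, $x\notin\PC$.

{\it Step 3. The nest of $x$ shrinks.} Let $s$ be the period of $x$, and fix a
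large $n$. The pieces of depth at least $n$ along the orbit of $x$ contain no
critical point. So $f^s:Y_{n+s}(x)\to Y_n(x)$ has a holomorphic inverse $\phi$,
with $\phi(x)=x$ and $\phi^j(Y_n(x))=Y_{n+js}(x)$. The set
$f^n(I(x))\subset I(f^n(x))$ misses $\Gamma$, whereas
$f^n(\partial Y_n(x))\subset\Gamma$. Therefore $I(x)\subset Y_n(x)$, and
$\phi^j(Y_n(x))$ is relatively compact in $Y_n(x)$ for large $j$. By the Schwarz
lemma, $x$ is repelling and $\diam Y_m(x)\to0$ as $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:horseshoe}
If there is a puzzle adapted to $X$, then $f$ has a nice horseshoe for
$\Omega_\infty$. If $X=\partial\Omega$ for a bounded invariant attracting
component $\Omega$, then $f$ also has a nice horseshoe for $\Omega$.
\end{lemma}

\begin{proof}
Take $x$ from Lemma~\ref{lem:periodic}, and let $s$ be its period. Choose
$V=Y_n(x)$ so small that the local inverse $\phi$ of $f^s$ at $x$ maps $V$ into
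itself, and that $V$ is disjoint from every critical orbit whose closure does
not contain $x$. Choose $x'\in(X\cap V)\setminus\{x\}$ and $j\ge1$ with
$f^{sj}(x')=x$. As $x\notin\PC$, there is a local inverse $\psi$ of $f^{sj}$
with $\psi(x)=x'$. For large $i$, put
\[
 F_0=\phi^{i+j},\qquad F_1=\psi\circ\phi^i .
\]
These are inverse branches of $f^{s(i+j)}$ on $V$. Their images shrink to $x$
and $x'$ as $i\to\infty$, which gives (H1). Condition (H3) holds because
$x\in F_0(V)$. For $\Omega_\infty$, condition (H2) follows from complete
invariance.

Suppose now that $X=\partial\Omega$ with $\Omega$ bounded. The iterates of
$f|_{\overline\Omega}$ are conjugate to Blaschke products, so they are
relatively open. Hence each point of $\Omega$ close to $x$ has a preimage under
$f^{sj}$ in $\Omega$ close to $x'$. By local injectivity, this preimage is its
image under $\psi$. The same argument applies to $\phi$. So (H2) holds for
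$\Omega$ if $n$ and $i$ are large.
\end{proof}

\subsection{Existence of adapted puzzles}

If a puzzle is adapted to $X$ for $f$, then it is also adapted to $X$ for every
iterate of $f$. We may therefore pass to iterates in the next two lemmas.

\begin{lemma}\label{lem:bounded}
Let $\Omega$ be a bounded periodic attracting or parabolic component. Then some
iterate of $f$ has a puzzle adapted to $\partial\Omega$.
\end{lemma}

\begin{proof}
All but finitely many cycles of $f$ are repelling. So, after passing to an
iterate, we may assume that $\Omega$ is invariant and that $\partial\Omega$
contains a repelling fixed point $p$. The corresponding fixed point of the
Blaschke product is repelling too. Linearizing it gives an invariant arc in
$\Omega$ that lands at $p$. By Fact~\ref{fact:known}(3), after passing to a
further iterate, an invariant ray in $\Omega_\infty$ also lands at $p$. We
obtain a compact arc $\sigma$ through $p$, with one side in $\Omega$ and the
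other in $\Omega_\infty$, and a subarc $\sigma'$ that is a neighborhood of $p$
in $\sigma$, such that $f(\sigma')=\sigma$.

Let $T$ be a small closed invariant disk around the attracting fixed point in
$\Omega$. In the parabolic case, let $T\subset\Omega\cup\{a\}$ be a closed
attracting petal at the parabolic point $a$. In both cases $f(T)\subset T$, and
each compact subset of $\Omega$ is eventually mapped into $T$. Hence
$f^n(\sigma\setminus\sigma')\subset T\cup T_\infty$ for all $n$ larger than some
$n_0$. Since $f^{n+1}(\sigma)=f^n(\sigma)\cup f^{n+1}(\sigma\setminus\sigma')$,
the set
\[
 \Gamma=T_\infty\cup T\cup f^{n_0+1}(\sigma)
\]
is a puzzle. It lies in $\Omega\cup\Omega_\infty\cup\{\infty\}$, except for at
most two points of $\partial\Omega$. Every compact subset of
$\Omega\cup\Omega_\infty$ lies in $f^{-n}(\Gamma)$ for large $n$, so impressions
are disjoint from $\Omega\cup\Omega_\infty$.

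Let $x\in X_*$ and $x'\in\partial\Omega\setminus\{x\}$. Choose iterated
preimages $p_1,p_2\in\partial\Omega$ of $p$ that separate $x$ from $x'$ on
$\partial\Omega$. Through each $p_i$ passes a short arc, with one side in
$\Omega$ and the other in $\Omega_\infty$, that is mapped into $\sigma$ by an
iterate of $f$. Join the two inner sides within $\Omega$ and the two outer sides
within $\Omega_\infty$. The result contains a Jordan curve $\gamma$ that
consists of a crosscut of $\Omega$ and a crosscut of
$\C\setminus\overline\Omega$, both with endpoints $p_1,p_2$. This curve
separates $x$ from $x'$, and $\gamma\subset f^{-n}(\Gamma)$ for large $n$. For
such $n$, we have $x'\notin\overline{Y_n(x)}$.

This proves (A1). It also shows that $I(x)\cap\partial\Omega=\{x\}$. Hence
$I(x)\cap\Gamma=\varnothing$ for every $x\in X_*$, which gives (A2).
\end{proof}

\begin{lemma}\label{lem:unbounded}
Suppose that $\J$ is disconnected, or that all fixed points of $f$ in $\C$ are
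repelling. Then some iterate of $f$ has a puzzle adapted to $\J$.
\end{lemma}

\begin{proof}
If $\J$ is disconnected, take $\Gamma=T_\infty$. Some Jordan curve in
$\Omega_\infty$ separates $\J$, and it lies in $f^{-n}(\Gamma)$ for large $n$.
This gives (A1), and no impression meets $\Gamma$.

Suppose that $\J$ is connected and that all fixed points are repelling. There
are $d$ distinct fixed points but only $d-1$ fixed rays. By
Fact~\ref{fact:known}(2), some fixed point $\alpha$ is the landing point of a
periodic ray $R_1$ with $R_2:=f(R_1)\ne R_1$. Pass to an iterate that fixes both
rays, and put
\[
 \ell=R_1\cup\{\alpha\}\cup R_2,\qquad\Gamma=T_\infty\cup\ell .
\]
Each component of $\C\setminus\ell$ contains infinitely many rational rays, and
only finitely many of them land at $\alpha$. So both components meet $\J$, which
gives (A1).

An impression can meet $\Gamma$ only at $\alpha$. Each iterate $f^n$ is
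injective near $\alpha$ and maps $\ell$ homeomorphically onto itself. Hence
$f^{-n}(\Gamma)$ coincides with the arc $\ell$ near $\alpha$. It follows that at
most two pieces of each depth have $\alpha$ in their closure. So at most two
nests have $\alpha$ in their impression, which gives (A2).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:existence}}

There are finitely many bounded periodic attracting or parabolic components. By
Lemma~\ref{lem:bounded}, one iterate of $f$ leaves all of them invariant and has
a puzzle adapted to the boundary of each. Lemma~\ref{lem:horseshoe} gives a nice
horseshoe for each attracting one. If there is at least one component of either
type, that lemma also gives a nice horseshoe for $\Omega_\infty$.

If there is no such component and $f$ has no irrationally neutral fixed point,
then all fixed points of $f$ in $\C$ are repelling. In this case we apply
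Lemmas~\ref{lem:unbounded} and~\ref{lem:horseshoe}.
\qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:count}}\label{sec:proofs}

\subsection{Counting inverse branches}

By~\cite{DU91,P93}, see also~\cite[Theorem~1.1]{McMullen}, there is a Borel
probability measure $m$ on $\J$ such that
\[
 m(f(A))=\int_A|Df|^\delta\,dm
\]
for every Borel set $A$ on which $f$ is injective. Every open set that meets
$\J$ has positive measure, because one of its iterates covers $\J$. Also
$0<\delta\le2$. The next lemma is a standard consequence; compare~\cite{AL08}.

\begin{lemma}\label{lem:conformal}
Let $V$ be a bounded simply connected domain that meets $\J$, and let $y\in V$.
There is $C>0$ such that, for every $r>0$, at most $Cr^{-\delta}$ inverse
branches $\phi$ on $V$ satisfy $|D\phi(y)|\ge r$.
\end{lemma}

\begin{proof}
Fix a ball $B\Subset V$ centered at a point $x\in\J$. By the Koebe distortion
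theorem, there is $K\ge1$ such that $K^{-1}\le|D\phi|/|D\phi(y)|\le K$ on $B$
for every inverse branch $\phi$ on $V$.

The inverse branches on $V$ are uniformly bounded. Every limit of branches with
times tending to infinity is constant. Otherwise, by Hurwitz's theorem,
infinitely many iterates would map a fixed neighborhood of a point of $\J$ into
$V$, although this neighborhood meets $\Omega_\infty$. Hence there is $n_0$ such
that $\sup_B|D\phi|<1/(2K^2)$ for every branch with time greater than $n_0$.

For $\rho>0$, let $\mathcal G(\rho)$ be the set of branches with
$\rho\le|D\phi(y)|<2\rho$. Suppose that $z\in\phi(B)\cap\psi(B)$, where
$\phi,\psi\in\mathcal G(\rho)$ have times $n\le n'$. If $n=n'$, then
$\phi=\psi$. In any case, $f^n\circ\psi$ is an inverse branch with time $n'-n$.
Its derivative at $f^{n'}(z)\in B$ has modulus
\[
 |Df^n(z)|/|Df^{n'}(z)|\ge1/(2K^2),
\]
so $n'-n\le n_0$. Thus each point lies in at most $n_0+1$ of the sets $\phi(B)$,
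$\phi\in\mathcal G(\rho)$. Each of them has measure at least
$(\rho/K)^\delta m(B)$. Therefore $\#\mathcal G(\rho)\le C_1\rho^{-\delta}$. Sum
this bound over $\rho=2^jr$, $j\ge0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}

\begin{proof}[Proof of \textnormal{(1)}]
Let $g=f^p$ be the iterate given by Proposition~\ref{prop:existence}. The sets
$\J$, $\Pcl$ and $\Bas$ are the same for $g$ as for $f$, and the measure $m$ is
conformal for $g$ with the same exponent. If $f^n(w)=y$ and $n=pn'+j$ with
$0\le j<p$, then $y'=g^{n'}(w)$ belongs to the finite set $f^{-j}(y)$. Moreover,
$|Df^n(w)|=|Df^j(y')|\,|Dg^{n'}(w)|$. So~\eqref{eq:count} for $g$ at all these
points $y'$ implies~\eqref{eq:count} for $f$ at $y$. We may therefore replace
$f$ by $g$. Then all periodic components of $\Bas$ are invariant. Each of them
has a nice horseshoe, except possibly $\Omega_\infty$ when
$\J\not\subset\Pcl$.

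Let $\Omega$ be an invariant component with a nice horseshoe $(V,F_0,F_1)$, and
choose $y\in(V\cap\Omega)\setminus\Pcl$. Proposition~\ref{prop:branches} and
Lemma~\ref{lem:conformal} give
\[
 \#\Tree_y(r)\le C\bigl(r\log^{-\beta_0}(1/r)\bigr)^{-\delta}\qquad(0<r<r_0).
\]
Since $\#\Tree_y(r)$ is nonincreasing in $r$, this proves~\eqref{eq:count} at
$y$ with exponent $\delta\beta_0$.

If $\J\not\subset\Pcl$, choose a disk $V$ that meets $\J$ and misses $\Pcl$, and
a point $y\in V\cap\Omega_\infty$. Each $(n,w)\in\Tree_y(r)$ defines an inverse
branch on $V$, so Lemma~\ref{lem:conformal} applies directly.

There are finitely many invariant components. Thus, for one value of $\beta$,
the estimate~\eqref{eq:count} holds at some point of each of them.
By~\eqref{eq:path}, if it holds at one point of a component $\Omega'$ of $\Bas$,
it holds at every point of $\Omega'\setminus\Pcl$. Now let $\Omega'$ be
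arbitrary, and choose $j$ such that $f^j(\Omega')$ is invariant. As
$\Pcl\cap\Bas$ is countable, there is $y\in\Omega'$ with $f^j(y)\notin\Pcl$. The
map $(n,w)\mapsto(n+j,w)$ sends $\Tree_y(r)$ injectively into
$\Tree_{f^j(y)}(r/|Df^j(y)|)$. So~\eqref{eq:count} holds at $y$, and hence
throughout $\Omega'\setminus\Pcl$.
\end{proof}

\begin{proof}[Proof of \textnormal{(2)}]
For $t>\delta$, convergence follows from~\eqref{eq:count} by grouping the terms
according to the dyadic size of $|Df^n(w)|$.

Let $0<t<\delta$, and choose a compact forward invariant uniformly expanding set
$\Lambda\subset\J$ with $\dim_H\Lambda>t$. There is $a>0$ such that, for all
$x\in\Lambda$ and $n\ge0$, an inverse branch of $f^n$ on $B(f^n(x),2a)$ sends
$f^n(x)$ to $x$. Choose a finite set $Y$ of iterated preimages of $y$ that meets
$B(z,a)$ for every $z\in\J$. By the Koebe distortion theorem, for each $n$ the
set $\Lambda$ is covered by the balls $B(w,C|Df^n(w)|^{-1})$ with
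$w\in f^{-n}(Y)$. If $\Xi_t(y)$ converged, the sum of the $t$-th powers of their
radii would tend to zero as $n\to\infty$. This would give $\dim_H\Lambda\le t$,
a contradiction. Divergence for $t\le0$ follows as well.
\end{proof}

\begin{proof}[Proof of \textnormal{(3)}]
We may assume that $\delta<2$ and that $r$ is small. Let $T\subset\sphere$ be an
open neighborhood of $\infty$ and of the attracting cycles, with $f(T)\subset T$
and $\overline T\subset\Bas\cup\{\infty\}$. The set
$A=f^{-1}(\overline T)\setminus T$ is a compact subset of $\Bas$ that contains
no periodic point. The orbit of each point of $\Bas\setminus T$ meets $A$.

Cover $A$ by finitely many disks $B(a_i,\rho_i)$, with $a_i\in A$, such that
each $B_i=B(a_i,4\rho_i)$ lies in $\Bas$, is disjoint from $f^n(B_i)$ for all
$n\ge1$, and meets $\Pcl$ at most in $a_i$. Put $y_i=a_i+\rho_i$.

Let $z\in\Bas$ with $\dist(z,\J)<r$. Since $r$ is small, $z\notin T$, so
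$f^n(z)\in B(a_i,\rho_i)$ for some $n$ and $i$. Let $W\ni z$ be the pullback of
$B_i$ with time $n$. By Lemma~\ref{lem:nice}(1), its degree $e$ is at most $D$.
The only possible critical value of $f^n|_W$ is $a_i$. Hence there is a
conformal map $\psi$ from the unit disk onto $W$ with
\[
 f^n(\psi(\zeta))=a_i+4\rho_i\zeta^e .
\]
Put $w=\psi(4^{-1/e})$, so that $f^n(w)=y_i$. Both $z$ and $w$ lie in
$\psi(\{|\zeta|\le4^{-1/D}\})$, and $W$ misses $\J$. By the Koebe distortion
theorem, $|Df^n(w)|^{-1}$ is comparable to $|D\psi(0)|$, and
\[
 |z-w|\le C|Df^n(w)|^{-1},\qquad
 |Df^n(w)|^{-1}\le C\dist(z,\partial W)\le Cr,
\]
where $C$ is independent of $z$ and $r$.

The set in~(3) is thus covered by the balls $B(w,C|Df^n(w)|^{-1})$ with
$f^n(w)\in\{y_i\}$ and $|Df^n(w)|^{-1}\le Cr$. Put $r_j=2^{-j}Cr$. By~(1), the
total area of these balls is at most
\[
 C_1\sum_{j\ge0}r_j^2\sum_i\#\Tree_{y_i}(r_{j+1})
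 \le C_2\sum_{j\ge0}r_j^{2-\delta}\log^\beta(1/r_{j+1})
 \le C_3\,r^{2-\delta}\log^\beta(1/r). \qedhere
\]
\end{proof}

\subsection{Proof of the dimension formula}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\area\J>0$, then $\dim_H\J=2$, and~\eqref{eq:chain} gives the result.

Suppose that $\area\J=0$. As in~\cite{Bishop}, we count balls by the area of a
neighborhood of $\J$. By Sullivan's theorem and the classification of periodic
Fatou components~\cite{Milnor}, the hypotheses give $\C\setminus\J=\Bas$. So, by
Theorem~\ref{thm:count}(3), the $r$-neighborhood of $\J$ has area at most
$Cr^{2-\delta}\log^\beta(1/r)$.

Let $E$ be a maximal $r$-separated subset of $\J$. The balls of radius $r$
centered at $E$ cover $\J$. The balls of radius $r/2$ centered at $E$ are
disjoint and lie in the $r$-neighborhood of $\J$. Therefore
\[
 \#E\le\frac{4C}{\pi}\,r^{-\delta}\log^\beta(1/r).
\]
Hence $\overline{\dim}_B\J\le\delta$, and the first four numbers
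in~\eqref{eq:chain} are equal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quadratic}]
Every quadratic polynomial belongs to $\mathscr P$. If $f$ has no parabolic
cycle, Theorem~\ref{thm:main} applies. Otherwise the critical point lies in the
parabolic basin, so $\J$ contains no critical point. In that case
$\dim_B\J=\dim_H\J$ by~\cite{DU92}, and $\dim_H\J=\dhyp(f)$
by~\cite[Theorems~1.1 and~1.2]{McMullen}.
\end{proof}

\end{document}
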